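# Refined asymptotics at isolated singularities of the Yamabe equation in dimensions $n\ge 30$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Korevaar, Mazzeo, Pacard and Schoen proved that a solution of the flat Yamabe equation with a nonremovable isolated singularity is asymptotic to a deformed Fowler solution. For general smooth background metrics this is known to hold when $n\le29$ and to fail when $n\ge30$. We prove it in all dimensions $n\ge30$, with no growth assumption on the solution, for a class of metrics that includes generic metrics and all conformally Einstein metrics. The remainder has the optimal order four. We also determine exactly which vanishing orders $\ell$ of the Weyl tensor at the singular point guarantee the theorem: $\ell\le3$ for $30\le n\le51$, and $\ell\le1$ for $n\ge52$.

## 1. Introduction

Let $g$ be a smooth metric near $0\in\mathbb R^n$, with Weyl tensor $W$. Put
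$$m=\tfrac{n-2}2,\quad p=\tfrac{n+2}{n-2},\quad \kappa=\tfrac{n(n-2)}4,\quad c_n=\tfrac{n-2}{4(n-1)},\quad L_g=\Delta_g-c_nR_g .$$
We study smooth solutions of
$$-L_gu=\kappa u^p,\qquad u>0,\qquad\text{in a punctured neighbourhood of }0. \tag{1}$$
Let $v_\varepsilon$ be the positive periodic or constant solution of $v''-m^2v+\kappa v^p=0$ with $v(0)=\min v=\varepsilon$. With $\theta=x/|x|$, the deformed Fowler solutions are
$$u_{\varepsilon,a,T}(x)=|x|^{-m}\,\big|\theta-|x|a\big|^{-m}\,v_\varepsilon\Big(T-\log|x|+\log\big|\theta-|x|a\big|\Big),\qquad a\in\mathbb R^n,\ T\in\mathbb R .$$

### Known results

**Flat metrics.** Refining Caffarelli–Gidas–Spruck [CGS], Korevaar–Mazzeo–Pacard–Schoen [KMPS, Theorem 1] proved that either $u$ extends smoothly across $0$, or
$$u=u_{\varepsilon,a,T}\,(1+O(|x|^\alpha))\quad\text{for some }\alpha>1. \tag{2}$$
Han–Li–Li [HLL] obtained expansions to all orders, and Han–Hung–Wu [HHW] obtained convergent expansions.

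**Arbitrary metrics, $n\le29$.** Fowler asymptotics were proved by Marques [M] for $n\le5$ and by Xiong–Zhang [XZ] for $n=6$. Han–Jiang–Wang–Xiong–Zhang [H1] proved the alternative (2) for $7\le n\le29$.

**Dimensions $n\ge30$.** The alternative fails for certain metrics that are round to infinite order at $0$ [H2]. To my knowledge, the existing positive results for metrics that are not conformally flat all assume a growth bound on $u$. Han–Xiong–Zhang [HXZ] assume that $u=O(|x|^{2-n})$ and that $g$ is flat to order $m$. In [H1] the assumption is $u=O(|x|^{-m})$. The appendix of [H2] gives local Fowler-type solutions and their second-order asymptotics in every dimension.

### New results

Let $\ell(g)\in\{0,1,\dots,\infty\}$ be the least $\ell$ with $\nabla^\ell W(0)\neq0$. Set
$$\ell_*(n)=4\quad(30\le n\le51),\qquad \ell_*(n)=2\quad(n\ge52).$$

**Theorem 1.** *Let $n\ge30$ and let $u$ solve (1). Assume one of the following:*

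* *(a) $\ell(g)<\ell_*(n)$;*
* *(b) $|x|^2|\Delta_gW|\le C\,(|W|+|x||\nabla W|)$ near $0$;*
* *(c) $|\Delta_gW|^2\,u^{(n-18)/(n-2)}\to0$ as $x\to0$.*

*Then either $u$ extends smoothly across $0$, or there are $\varepsilon,a,T$ such that, in conformal normal coordinates at $0$,*
$$u=u_{\varepsilon,a,T}\,\big(1+O(|x|^4)\big). \tag{3}$$
*If $W(0)\ne0$, no solution satisfies (3) with $o(|x|^4)$ in place of $O(|x|^4)$.*

In (3), $g$ has been replaced by the conformal metric described in (F2) below, and $u$ has been transformed accordingly.

**Theorem 2.** *Let $n\ge30$ and $\ell_*(n)\le\ell\le\infty$. There are a smooth metric $g$ with $\ell(g)=\ell$ and a solution of (1) such that $\limsup_{x\to0}|x|^Ku(x)=\infty$ for every $K$.*

Thus (a) is sharp in every dimension $n\ge30$. The case $\ell=\infty$ of Theorem 2 is essentially contained in [H2]. The finite orders are new.

**Corollary 3.** *Let $n\ge30$. The conclusion of Theorem 1 holds for every solution in each of these cases:*

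1. *$g$ is conformal to a metric with divergence-free Weyl tensor, for example an Einstein metric or a flat metric.*
2. *$\ell(g)<\infty$, and the leading Taylor polynomial of $W$ and its gradient have no common zero on the unit sphere.*
3. *The singular point lies in the open dense subset $\{W\ne0\}\cup\operatorname{int}\{W=0\}$ of an arbitrary Riemannian manifold.*
4. *The singular point is arbitrary, and $g$ lies in a certain open dense set of metrics on a given closed manifold.*

*Proof.* Condition (b) is conformally invariant. In case 1 the Bianchi identity gives $\Delta W=\mathrm{Rm}*W$, hence (b). In case 2 we have $|W|+|x||\nabla W|\ge c|x|^{\ell(g)}$, hence (b). In case 3, (b) is immediate. For case 4, the algebraic Weyl tensors form a space of dimension greater than $n$. By transversality, $W$ has no zero for an open dense set of metrics. ∎

Condition (c) covers the hypotheses of [HXZ] for smooth $g$, since the quantity in (c) is then $O(|x|^8)$. When $\ell(g)=\infty$, it covers every solution of polynomial growth.

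### Method and credit

The main step is the bound $u=O(|x|^{-m})$. If it fails, we transplant a bubble to $S^n$ and extend $u$ to a bounded global supersolution of the linearized equation. This produces a nonzero polynomial tensor on which a Pohozaev form is nonpositive. We then show that the form is positive, in every dimension, on polynomials whose linearized Weyl tensor is harmonic.

The use of the convexity of $u^p$ in place of moving spheres appears in [H1]. Pohozaev forms come from the compactness theory of Li–Zhang [LZ] and Khuri–Marques–Schoen [KMS]. The metrics in Theorem 2 are variants of those of Brendle [Br] and Brendle–Marques [BM].

The thresholds $\ell_*(n)$ also occur in the work of Gong–Li–Matos [GLM], which concerns blow-up of sequences of smooth solutions on closed manifolds. I do not claim that the low-degree numerical inequalities behind these thresholds are new. They are proved here in the form needed.

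### Quoted results

From now on $n\ge30$. Let $B(y)=(2/(1+|y|^2))^m$. Besides standard elliptic theory and representation theory, we use the following.

**(F1)** [CGS] Every positive solution of $-\Delta u=\kappa u^p$ on $\mathbb R^n$ has the form $\lambda^{-m}B((y-y_0)/\lambda)$.

**(F2)** [LP, G; see also H1, §2] At each point there is a conformal metric, with conformal factor $1$ at that point, whose normal coordinates satisfy $\det g=1$. In these *conformal normal coordinates*,
$$g=e^h,\qquad \operatorname{tr}h=0,\qquad h(x)x=0,\qquad h=O(|x|^2),\qquad R_g=O(|x|^2),\qquad \Delta R_g(0)=-\tfrac16|W(0)|^2 .$$
The size of the chart and the $C^{n+3}$ bounds are locally uniform in the base point.

**(F3)** [H1, Lemma 2.2] A solution of (1) lies in $L^p$ near $0$ and solves the equation across $0$ in distributions. By the weak Harnack inequality, $u\ge c>0$ near $0$.

**(F4)** [H1, Theorem 1.3 and the discussion following it] Let $n\ge7$ and let $g$ be any smooth metric. If $u$ solves (1) and $u=O(|x|^{-m})$, then either $u$ extends smoothly, or
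$$|x|^mu=v_\varepsilon(T-\log|x|)+O(|x|^\beta)$$
in normal coordinates, for some $\varepsilon$, $T$ and $\beta>0$.

**(F5)** [Br] If $h$ is small and trace-free, then
$$R_{e^h}=\partial_i\partial_jh_{ij}-\partial_i(h_{ij}\partial_lh_{jl})+\tfrac12|\operatorname{div}h|^2-\tfrac14|\partial h|^2+O\big(|h|^2|\partial^2h|+|h||\partial h|^2\big).$$

## 2. A quadratic form on the sphere

Identify $\mathbb R^n$ with $S^n\setminus\{N\}$, so that the round metric is $g_0=B^{4/(n-2)}|dy|^2$. The components of
$$\omega=\frac{(2y,\ |y|^2-1)}{1+|y|^2}$$
span the kernel of $-\Delta_{g_0}-n$. In Sections 2–4, unmarked integrals are over $(S^n,g_0)$, and $\|\cdot\|$ is the $H^1(S^n)$ norm.

We regard a trace-free symmetric matrix field $h(y)$ as a field of endomorphisms on $S^n$, and put $g_h=g_0(e^h\cdot,\cdot)$. This metric has the same volume form as $g_0$. With $\langle y\rangle=1+|y|$,
$$|\nabla^jh|_{g_0}\le C\sum_{i\le j}\langle y\rangle^{i+j}|\partial^ih| . \tag{4}$$
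In particular, polynomial fields of degree less than $m$ lie in $H^1(S^n)$.

Every metric on $S^n$ can be written uniquely as $U^{4/(n-2)}g_h$. For this metric, the functional $c_n\int R\,dv-m^2\mathrm{Vol}$ equals
$$E(h,U)=\int\big(|dU|^2_{g_h}+c_nR_{g_h}U^2-m^2U^{p+1}\big).$$
So $E$ is invariant under diffeomorphisms, and $(0,1)$ is a critical point. After an integration by parts, the integrand is a smooth function of the $1$-jet of $(h,U)$. Also
$$D_UE[f]=2\int(-L_{g_h}U-\kappa U^p)f .$$

Let $\mathcal D$ be the conformal Killing operator. In the coordinates $y$,
$$(\mathcal DY)_{ij}=\partial_iY_j+\partial_jY_i-\tfrac2n(\partial_lY_l)\delta_{ij}.$$
Every trace-free $h\in H^1$ splits as $h=h^{TT}+\mathcal DY_h$, where $h^{TT}$ is $g_0$-divergence-free and $\|Y_h\|_{H^2}\le C\|h\|$. Define
$$q(h,h')=\int\big(\langle\nabla h^{TT},\nabla h'^{\,TT}\rangle+2\langle h^{TT},h'^{\,TT}\rangle\big).$$
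This form is nonnegative, $O(n)$-invariant and continuous on $H^1$.

The Hessian of $E$ at $(0,1)$ is
$$E''[(h,w),(h',w')]=-\frac{c_n}2\,q(h,h')+2\int(\nabla z\cdot\nabla z'-nzz'), \tag{5}$$
where $z=w-\frac mn\operatorname{div}_{g_0}Y_h$ and $z'$ is defined likewise. Indeed, the pairs $(\mathcal DY,\frac mn\operatorname{div}_{g_0}Y)$ are tangent to the diffeomorphism orbit, so they lie in the kernel of $E''$. After subtracting them, (5) is the classical second variation formula in transverse-traceless and conformal directions [Be, Theorem 4.60].

Fix $\tau_1,\dots,\tau_{n+1}\in C_c^\infty(S^n\setminus\{N\})$ with $\int\tau_i\omega_j=\delta_{ij}$. Note that $y\cdot\partial$ is a smooth vector field on $S^n$.

**Lemma 4.** *Let $h_k$ be smooth and trace-free, with $h_k\to0$ in $W^{2,2n}(S^n)$. For large $k$ there are smooth functions $U_k\to1$ in $C^1$ and vectors $\mathbf c_k\to0$ in $\mathbb R^{n+1}$ such that*
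$$-L_{g_{h_k}}U_k-\kappa U_k^p=\mathbf c_k\cdot\omega,\qquad \int(U_k-1)\tau_i=0 .$$
*They satisfy*
$$\frac{c_n}2\,q(h_k,\,y\cdot\partial h_k)+2m\int(\mathbf c_k\cdot\omega)\,\omega_{n+1}=o(|\mathbf c_k|)+o\big(\|h_k\|\,\|y\cdot\partial h_k\|\big). \tag{6}$$

*Proof.* The map $(w,\mathbf c)\mapsto\big((-\Delta_{g_0}-n)w-\mathbf c\cdot\omega,\ (\int w\tau_i)_i\big)$ is an isomorphism from $W^{2,2n}\times\mathbb R^{n+1}$ to $L^{2n}\times\mathbb R^{n+1}$. The implicit function theorem gives $U_k$ and $\mathbf c_k$.

Drop the index $k$ and put $w=U-1$. Since $(h,w)\to0$ in $C^1$,
$$DE(h,U)[(h',w')]=E''[(h,w),(h',w')]+o(1)\,\|(h,w)\|\,\|(h',w')\| .$$
Take $h'=0$ and use (5). The choice $w'=\omega_i$ gives $\mathbf c=o(\|(h,w)\|)$. A general $w'$ then gives
$$\|(-\Delta_{g_0}-n)z\|_{H^{-1}}=o(\|(h,w)\|).$$
Because $\int w\tau_i=0$, we have $\|w\|\le C\|(-\Delta_{g_0}-n)w\|_{H^{-1}}$. Hence $\|w\|\le C\|h\|$. Taking $w'=0$ now yields
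$$D_hE(h,U)[h']=-\frac{c_n}2\,q(h,h')+o(\|h\|\,\|h'\|).$$

The dilation $y\mapsto e^sy$ replaces $(h,U)$ by $\big(h(e^sy),\ e^{ms}(BU)(e^sy)/B(y)\big)$ and preserves $E$. Differentiating at $s=0$ gives
$$D_hE(h,U)[y\cdot\partial h]+2\int(\mathbf c\cdot\omega)\,(y\cdot\partial U-m\,\omega_{n+1}U)=0 .$$
Since $U\to1$ in $C^1$, this proves (6). ∎

**Lemma 5.** *Let $T,T'$ be smooth symmetric matrix fields on $\mathbb R^n\setminus\{0\}$, homogeneous of degree $0$, both satisfying*
$$\operatorname{tr}T=0,\qquad Ty=0,\qquad \partial_i\partial_jT_{ij}=0. \tag{7}$$
*For $0\le\alpha,\beta<m$,*
$$q(|y|^\alpha T,|y|^\beta T')=I(\alpha+\beta)\,\big(\alpha\beta\langle T,T'\rangle_{L^2(S^{n-1})}+\mu(T,T')\big),$$
*where*
$$I(s)=\int_0^\infty B(r)^2r^{s+n-3}dr,\qquad \mu(T,T')=\int_{S^{n-1}}\big(\partial T\cdot\partial T'-2\operatorname{div}T\cdot\operatorname{div}T'\big).$$
*Moreover $\mu(T,T)\ge0$.*

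*Proof.* Let $H\in C_c^\infty(\mathbb R^n\setminus\{0\})$ satisfy (7). Since $B$ is radial, $e^{-sH}\partial B=\partial B$. By (F5), $L_{e^{sH}}B=\Delta B+O(s^2)$. So $E''[(H,0),(0,\cdot)]=0$, and the function $z$ associated with $(H,0)$ in (5) lies in the kernel of $-\Delta_{g_0}-n$.

Also $E(sH,1)-E(0,1)=c_n\int_{\mathbb R^n}R_{e^{sH}}B^2dy$. The divergence term in (F5) integrates to zero against $B^2$, because $Hy=0$. Comparing with (5) gives
$$q(H,H)=\int_{\mathbb R^n}B^2\big(|\partial H|^2-2|\operatorname{div}H|^2\big)\,dy .$$
The conditions (7) are preserved under multiplication by radial functions. Radial cutoffs and polarization therefore give the stated formula. The case $\alpha=\beta=0$ gives $\mu(T,T)\ge0$. ∎

The integral $I$ is a Beta integral, and
$$\frac{I(s+2)}{I(s)}=\frac{n-2+s}{n-4-s}. \tag{8}$$

## 3. Positivity of the Pohozaev form

Let $\mathcal S_j$ be the space of trace-free symmetric matrix polynomials that are homogeneous of degree $j$. Let $\mathcal V_j$ be the space of homogeneous polynomial vector fields of degree $j$. Put
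$$\mathcal P_j=\{H\in\mathcal S_j:Hy=0\},\qquad \mathcal Q_j=\mathcal S_j/\mathcal D\mathcal V_{j+1}.$$
Let $W'$ be the linearization of the Weyl tensor at the Euclidean metric. It is a homogeneous second-order operator with constant coefficients, and $W'\circ\mathcal D=0$.

**Lemma 6.** *For $j\ge2$, the operator $W'$ is injective on $\mathcal Q_j$, and the natural map $\mathcal P_j\to\mathcal Q_j$ is injective. For $2\le j<m$, the form $q$ is positive definite on $\mathcal P_j$.*

*Proof.* The first claim is the linearized Weyl–Schouten theorem. If $W'(H)=0$, the Bianchi identity shows that the linearized Schouten tensor is a Hessian $\partial^2\varphi$. Then $H+2\varphi\delta$ has zero linearized curvature, so it equals $\partial_aY_b+\partial_bY_a$ for some $Y$. These integrations can be done within homogeneous polynomials. Taking trace-free parts gives $H=\mathcal DY$.

For the second claim, suppose $(\mathcal DY)y=0$ with $Y\in\mathcal V_{j+1}$. Put $s=\frac2n\operatorname{div}Y$ and $f=y\cdot Y$. The hypothesis reads $jY=sy-\nabla f$. The inner product with $y$ gives $(2j+2)f=|y|^2s$. Taking the divergence then gives
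$$|y|^2\Delta s=-j(j-1)(n-2)\,s .$$
The operator $|y|^2\Delta$ has nonnegative eigenvalues on homogeneous polynomials. Hence $s=0$, $f=0$ and $Y=0$.

Finally, $q(H,H)=0$ implies $H=\mathcal DY_H$, and so $W'(H)=0$. ∎

**Proposition 7.** *Let $0\ne P\in\bigoplus_{2\le j<m}\mathcal P_j$. Then $q(P,y\cdot\partial P)>0$ in each of these cases:*

* *(i) $\Delta W'(P)=0$;*
* *(ii) $\deg P\le5$ and $n\le51$.*

*Proof.* Write $[j]$, $[j,1]$, $[j,2]$ for the irreducible $O(n)$-modules of traceless tensors with these Young diagrams. Different diagrams give inequivalent modules. The homogeneous polynomials of degree $j$ form $[j]+[j-2]+\cdots$. The Pieri rules for $O(n)$ are
$$[j]\otimes[1]=[j+1]+[j,1]+[j-1]\qquad(j\ge1),$$
$$[j]\otimes[2]=[j+2]+[j+1,1]+[j,2]+[j]+[j-1,1]+[j-2]\qquad(j\ge2).$$
Conformal Killing fields have degree at most two, so $\mathcal D$ is injective on $\mathcal V_{j+1}$ for $j\ge2$. Subtracting $\mathcal V_{j+1}$ from $\mathcal S_j$ gives
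$$\mathcal Q_2=\mathcal K_2:=[2,2],\qquad \mathcal Q_3=\mathcal K_3:=[3,2]+[2,1],$$
$$\mathcal Q_j\cong\mathcal Q_{j-2}+\mathcal K_j,\qquad \mathcal K_j:=[j,2]+[j-1,1]+[j-2]\qquad(j\ge4).$$
No two of the modules $\mathcal K_j$ share an irreducible constituent. In particular, each $\mathcal Q_j$ is multiplicity-free.

*Case (i).* For $j\ge4$, the Laplacian induces an equivariant surjection $\mathcal Q_j\to\mathcal Q_{j-2}$. Its kernel is therefore $\mathcal K_j$.

Write $P=\sum P_j$. The hypothesis gives $W'(\Delta P_j)=0$ for each $j$. By Lemma 6, the class of $P_j$ lies in $\mathcal K_j$; this is automatic for $j=2,3$. Since $\mathcal P_j$ embeds in $\mathcal Q_j$, the submodules generated by different $P_j$ share no constituent. By Schur's lemma they are $q$-orthogonal. Hence
$$q(P,y\cdot\partial P)=\sum_jj\,q(P_j,P_j)>0 .$$

*Case (ii).* For $j=4,5$, let $\mathcal P_j'$ be an invariant complement of $|y|^2\mathcal P_{j-2}$ in $\mathcal P_j$. The four spaces
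$$\mathcal P_2+|y|^2\mathcal P_2,\qquad \mathcal P_3+|y|^2\mathcal P_3,\qquad \mathcal P_4',\qquad \mathcal P_5'$$
are invariant under $y\cdot\partial$. They are mutually $q$-orthogonal, by parity and because $\mathcal Q_4$ and $\mathcal Q_5$ are multiplicity-free. Lemma 6 gives positivity on the last two.

Schur's lemma also shows that $\partial_i\partial_jH_{ij}=0$ on $\mathcal P_2$ and $\mathcal P_3$, and that $\Delta H=0$ and $\operatorname{div}H=0$ on $\mathcal P_2$. So Lemma 5 applies to $T=|y|^{-\alpha}H$, where $H\in\mathcal P_\alpha$ and $\alpha=2,3$.

Diagonalize the form $\mu$ with respect to the $L^2(S^{n-1})$ product. Its eigenvalues, also denoted by $\mu$, are nonnegative, and they equal $2n$ when $\alpha=2$. Let $T$ be an eigenvector and put $\beta=\alpha+2$. Positivity on the plane spanned by $|y|^\alpha T$ and $|y|^\beta T$ is equivalent to
$$4\alpha\beta\,(\alpha^2+\mu)(\beta^2+\mu)\,I(2\alpha)I(2\beta)>(\alpha+\beta)^2(\alpha\beta+\mu)^2\,I(\alpha+\beta)^2 .$$

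For $\alpha=2$, (8) turns this into $8(n+8)(n-8)>9(n+4)(n-10)$. This is $n^2-54n+152<0$, which holds for $30\le n\le51$.

For $\alpha=3$ we have $(9+\mu)(25+\mu)\ge(15+\mu)^2$. So it suffices that $15(n+6)(n-10)>16(n+4)(n-12)$. This is $(n-2)(n-66)<0$, which also holds. ∎

## 4. The upper bound

**Proposition 8.** *Under (a), (b) or (c), every solution of (1) satisfies $u=O(|x|^{-m})$.*

*Proof.* Suppose that $|x_k|^mu(x_k)\to\infty$ along a sequence $x_k\to0$. We pass to subsequences freely.

**Step 1: a bubble.** Maximize $(\frac12|x_k|-|x-x_k|)^mu(x)$ over $|x-x_k|\le\frac12|x_k|$, rescale about the maximum point, and apply (F1). After recentering, we obtain points $\xi_k\to0$ and scales $\lambda_k=o(|\xi_k|)$ at which the rescaled solutions converge to $B$ in $C^2_{loc}(\mathbb R^n)$.

Let $e^{h^{(k)}}$ and $u^{(k)}$ be the metric and the solution in conformal normal coordinates at $\xi_k$. Put
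$$\hat u_k(y)=\lambda_k^m\,u^{(k)}(\zeta_k+\lambda_ky)\,/\,B(y).$$
We can choose $\zeta_k=o(\lambda_k)$, and change $\lambda_k$ by a factor $1+o(1)$, so that
$$\int(\hat u_k-1)\tau_i=0\qquad(1\le i\le n+1).$$
This follows from the inverse function theorem, since translations and dilations of $B$ have relative derivatives $-m\omega_1,\dots,-m\omega_{n+1}$. We still have $\hat u_k\to1$ locally uniformly on $\mathbb R^n$. In the coordinate $y$, the puncture tends to infinity.

By (F3), $\hat u_k\ge c\lambda_k^m|y|^{2m}$ for $|y|\le c/\lambda_k$. So we can fix $K$ such that, with $\rho_k=K\lambda_k^{-1/2}$,
$$\hat u_k\ge3\quad\text{on }\{\rho_k/2\le|y|\le\rho_k\}. \tag{9}$$

**Step 2: a metric on the sphere.** Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$h_k(y)=\chi(|y|/\rho_k)\,h^{(k)}(\zeta_k+\lambda_ky),\qquad g_k=g_{h_k}.$$
For $i\le2$ we have $|\partial^ih_k|\le C\lambda_k^2\langle y\rangle^{2-i}$. By (4), $|\nabla^jh_k|\le C\lambda_k^2\langle y\rangle^{2+j}$ for $j\le2$. On the support of $h_k$ we have $\langle y\rangle\le C\lambda_k^{-1/2}$.

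Hence $h_k$ is bounded in $C^2(S^n)$, and $h_k\to0$ in $W^{2,2n}$ by dominated convergence. Let $U_k$ and $\mathbf c_k$ be given by Lemma 4.

**Step 3: a global supersolution.** Put
$$\mathcal L_k=-L_{g_k}-\kappa pU_k^{p-1},\qquad \phi_k=\hat u_k-U_k .$$
By conformal covariance, (F3) and convexity,
$$\mathcal L_k\phi_k+\mathbf c_k\cdot\omega=\kappa\big(\hat u_k^p-U_k^p-pU_k^{p-1}\phi_k\big)\ge0 \tag{10}$$
in distributions on $\{|y|<\rho_k\}$.

Let $\psi=1-\Lambda(1-\omega_{n+1})$, and let $\mathcal C=\{\psi>\frac12\}$, a cap about $N$. For $\Lambda\ge1$ we have $-\Delta_{g_0}\psi\ge n\Lambda/2$ on $\mathcal C$. The potential of $\mathcal L_k$ is uniformly bounded, and $g_k\to g_0$ in $C^1$. So for a fixed large $\Lambda$ and all large $k$,
$$\mathcal L_k\psi+\mathbf c_k\cdot\omega\ge0\quad\text{on }\mathcal C.$$

Near $\partial\mathcal C$ we have $\phi_k<\psi$. On the annulus in (9) we have $\phi_k>\psi$. Thus the following definitions are consistent:
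$$\tilde\phi_k=\begin{cases}\phi_k&\text{outside }\mathcal C,\\ \min(\phi_k,\psi)&\text{on }\mathcal C\cap\{|y|<\rho_k\},\\ \psi&\text{on }\{|y|>\rho_k/2\}\cup\{N\}.\end{cases}$$
The function $\tilde\phi_k$ is bounded on $S^n$. By Kato's inequality, a minimum of two supersolutions is a supersolution. Therefore
$$\nu_k:=\mathcal L_k\tilde\phi_k+\mathbf c_k\cdot\omega$$
is a nonnegative measure on $S^n$. Let $M_k$ be its total mass.

On each compact subset of $S^n\setminus\{N\}$ we have $\tilde\phi_k=\phi_k$ for large $k$. In particular, $\int\tilde\phi_k\tau_i=0$.

**Step 4: estimates in terms of $M_k$.** Consider the maps
$$(f,a)\mapsto\mathcal L_kf+\sum_i a_i\tau_i,\qquad \Big\{f\in W^{2,2n}:\int f\omega=0\Big\}\times\mathbb R^{n+1}\to L^{2n}.$$
They converge in norm to the corresponding map for $-\Delta_{g_0}-n$, which is an isomorphism. So each $F\in L^{2n}$ is the image of a pair $(f,a)$ with $\|f\|_\infty\le C\|F\|_{2n}$. For this pair, $\int\tilde\phi_kF=\int f\,d\nu_k$. By duality,
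$$\|\tilde\phi_k\|_{L^{2n/(2n-1)}}\le CM_k. \tag{11}$$

On a fixed compact subset of $S^n\setminus\{N\}$, (10) shows that $\nu_k$ has density at most $C\phi_k^2=o(1)|\phi_k|$. By (11), its mass there is $o(M_k)$. Hence $\int\omega\,d\nu_k=M_k(\omega(N)+o(1))$.

Now test the definition of $\nu_k$ against $\omega_i$. Using (11) and $\mathcal L_k\omega_i\to0$ in $L^{2n}$, we get
$$|\mathbf c_k|\le CM_k,\qquad \int(\mathbf c_k\cdot\omega)\,\omega_{n+1}=(1+o(1))M_k. \tag{12}$$

By (11) and (12), the measure $(1-\Delta_{g_k})\tilde\phi_k$ has total variation at most $CM_k$. The Green function of $1-\Delta_{g_k}$ is at most $C\operatorname{dist}^{2-n}$, uniformly in $k$. So the integral of $|\tilde\phi_k|$ over any ball of radius $r$ is at most $Cr^2M_k$. But $\tilde\phi_k\ge\frac12$ on a ball about $N$ of radius comparable to $1/\rho_k$. Therefore
$$M_k\ge c\rho_k^{2-n}\ge c\lambda_k^m. \tag{13}$$

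**Step 5: the limiting polynomial.** Let $D=\lfloor m/2\rfloor$, so that $D\ge7$ and $m/2<D+1<m$. Let $H_{k,j}\in\mathcal P_j$ be the Taylor term of $h^{(k)}$ of degree $j$. Put
$$\eta_k=\sum_{j=2}^D\lambda_k^j|H_{k,j}|+\lambda_k^{D+1}.$$
Taylor's theorem gives
$$|\partial^ih_k|\le C\eta_k\langle y\rangle^{D+1-i}\qquad(i\le2). \tag{14}$$
Since $D+1<m$, (4) gives $\|h_k\|+\|y\cdot\partial h_k\|\le C\eta_k$. By (6) and (12),
$$-\frac{c_n}2\,q(h_k,\,y\cdot\partial h_k)=(2m+o(1))M_k+o(\eta_k^2). \tag{15}$$
Together with (13), this shows that
$$\eta_k^2\ge c\lambda_k^m. \tag{16}$$

In particular, $\lambda_k^{D+1}=o(\eta_k)$. So $h_k/\eta_k$ converges in $C^5_{loc}(\mathbb R^n)$ to
$$P=\sum_{j=2}^DP_j\ne0,\qquad P_j=\lim_{k\to\infty}\lambda_k^jH_{k,j}/\eta_k\in\mathcal P_j .$$
By (14) and dominated convergence, $h_k/\eta_k\to P$ and $y\cdot\partial h_k/\eta_k\to y\cdot\partial P$ in $H^1(S^n)$. Since $M_k\ge0$, (15) gives
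$$q(P,y\cdot\partial P)\le0. \tag{17}$$

**Step 6: the contradiction.** In the coordinate $y$, the metrics $\lambda_k^{-2}g$ converge to the Euclidean metric. On bounded sets they have the same $(1,3)$ Weyl tensor as $e^{h_k}$. So, locally uniformly in $y$,
$$\lambda_k^{2+i}|\nabla^iW|_g\le C\eta_k\quad(0\le i\le3),\qquad \lambda_k^4|\Delta_gW|_g=\eta_k\big(|\Delta W'(P)|+o(1)\big). \tag{18}$$

Under (b), the first part of (18) and $\lambda_k=o(|\xi_k|)$ give $\lambda_k^4|\Delta_gW|=o(\eta_k)$.

Under (c), note that $u$ is comparable to $\lambda_k^{-m}$ for bounded $y$. So $|\Delta_gW|^2=o(\lambda_k^{m-8})$, and (16) again gives $\lambda_k^4|\Delta_gW|=o(\eta_k)$.

In both cases $\Delta W'(P)=0$, and (17) contradicts Proposition 7(i).

Now assume (a). If $\ell(g)\le1$, then (b) holds. Otherwise $n\le51$ and $\ell(g)\le3$. Then (18) with $i=\ell(g)$ gives $\eta_k\ge c\lambda_k^5$. Hence $\deg P\le5$, and (17) contradicts Proposition 7(ii). ∎

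## 5. The remainder of order four

We complete the proof of Theorem 1, following the bootstrap of [KMPS, §5]. Assume that the singularity is not removable. Use conformal normal coordinates at $0$, and put $r=|x|=e^{-t}$ and $v=r^mu$. By Proposition 8 and (F4),
$$v=v_*(t)+O(e^{-\beta t}),\qquad v_*=v_\varepsilon(\cdot+T),\quad\beta>0 .$$
Let
$$\mathcal J=\partial_t^2+\Delta_\theta-m^2+\kappa pv_*^{p-1}.$$
On spherical harmonics of degree one, $\mathcal J$ has the solutions $\psi_\pm=e^{\mp t}(mv_*\mp v_*')$; see [KMPS, §2.2]. They are positive, because Fowler solutions have negative energy and hence $v_*'^2<m^2v_*^2$.

**Lemma 9.** *Let $0<\beta<\alpha\le4$ with $\alpha\neq1$. Suppose that $w$ and $\nabla w$ are $O(e^{-\beta t})$, and that $\mathcal Jw=O(e^{-\alpha t})$. Then*
$$w=\psi_+(t)\,a\cdot\theta+O(e^{-\alpha t})$$
*for some $a\in\mathbb R^n$. One may take $a=0$ if $\alpha<1$ or $\beta>1$.*

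*Proof.* Decompose $w$ into spherical harmonics.

In degree zero, the homogeneous equation has the periodic solution $v_*'$, or trigonometric solutions if $v_*$ is constant. So its propagator is $O(1+|t-s|)$. Integrating from $t=\infty$ gives the bound $O(e^{-\alpha t})$.

In degree one, variation of constants with $\psi_\pm$ gives the claim.

Let $w^\perp$ be the remaining part of $w$. Since $\psi_+>0$, the operator $-\mathcal J$ is nonnegative in degree one. The next eigenvalue of $-\Delta_\theta$ is larger by $n+1$. So for bounded Lipschitz $\zeta(t)$ vanishing near the initial time,
$$(n+1)\int\zeta^2|w^\perp|^2\le-\int\zeta^2w^\perp\mathcal Jw^\perp+\int\zeta'^2|w^\perp|^2 .$$
Choose $\delta>0$ with $(\alpha+\delta)^2<n+1$. Let $\zeta$ be a fixed cutoff times $\min(e^{\alpha t-\delta|t-s|},L)$, and let $L\to\infty$. This gives $\int_{|t-s|\le1}|w^\perp|^2\le Ce^{-2\alpha s}$. Elliptic estimates finish the proof. ∎

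Write
$$L_g-\Delta=\partial_i(b^{ij}\partial_j)-c_nR_g,\qquad b=g^{-1}-I.$$
By (F2), $bx=0$, $b=O(r^2)$ and $R_g=O(r^2)$. Also $\partial_ib^{ij}=O(r^2)$, because elements of $\mathcal P_2$ are divergence-free. The operator $\mathcal E=r^{m+2}(L_g-\Delta)r^{-m}$ has coefficients $O(e^{-2t})$ on the cylinder.

The function $V_a=r^mu_{\varepsilon,a,T}$ has the expansion
$$V_a=v_*+\psi_+\,a\cdot\theta+O(e^{-2t}),$$
which may be differentiated. For radial $f$ we have $b^{ij}\partial_jf=0$ and
$$\partial_i\big(b^{ij}\partial_j(f\,a\cdot x)\big)=f\,a_j\,\partial_ib^{ij}.$$
It follows that $\mathcal EV_a=O(e^{-4t})$, together with its derivatives.

The difference $w=v-V_a$ satisfies
$$\mathcal Jw=-\mathcal EV_a-\mathcal Ew+O\big((e^{-t}+|w|)\,|w|\big). \tag{19}$$
Suppose $w=O(e^{-\beta t})$ with $0<\beta\le4$. Elliptic estimates give the same bound for the derivatives of $w$. So (19) gives $\mathcal Jw=O(e^{-\alpha t})$ with $\alpha=\min(2\beta,\beta+1,4)$.

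Start with $a=0$, decreasing exponents slightly if necessary to avoid the value $1$. Repeated use of Lemma 9 reaches some $\beta\in(\frac12,1)$. The next application determines $a$ with $v-V_a=O(e^{-2\beta t})$. Three more applications give $v-V_a=O(e^{-4t})$. This is (3).

For optimality, suppose $w=o(e^{-4t})$ for some choice of parameters. Then (19) gives $\mathcal Jw=-\mathcal EV_a+O(e^{-5t})$. The divergence term in $L_g-\Delta$ has zero mean on spheres, because $bx=0$. By (F2), the spherical mean of $\mathcal EV_a$ is therefore
$$\frac{c_n}{12n}|W(0)|^2\,v_*(t)\,e^{-4t}+O(e^{-5t}).$$
Integrate against translates of a fixed nonnegative bump function of $t$, moving $\mathcal J$ onto the bump. This forces $W(0)=0$. Theorem 1 is proved. ∎

## 6. Proof of Theorem 2

Put $d=\ell_*(n)+2\in\{4,6\}$, so that $2d<m$. Write $x=(x',x_n)$. We place infinitely many bubbles on the $x_n$-axis.

### Step 1: a polynomial

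Take a nonzero algebraic Weyl tensor $\mathsf W$ on $\mathbb R^{n-1}$. Put $A_{ij}(x')=\sum_{k,l}\mathsf W_{ikjl}x_kx_l$, with zero $n$-th row and column. This matrix field is symmetric, trace-free, divergence-free and harmonic. It annihilates $x'$ and $e_n$.

For real coefficients $f_\alpha$, $\alpha=2,4,\dots,d$, put
$$H(x')=\sum_\alpha f_\alpha|x'|^{\alpha-2}A(x'),\qquad V(s)=\int_{\mathbb R^n}B(y)^2\,\big|\partial_y\big(H(sy')\big)\big|^2dy .$$
Integrate first in $y_n$, and then use polar coordinates in $y'$. The entries of $A$ are spherical harmonics on $S^{n-2}$ with eigenvalue $2n-2$. So, for some $c>0$,
$$V(s)=c\sum_{\alpha,\beta}f_\alpha f_\beta\,s^{\alpha+\beta}(\alpha\beta+2n-2)\,\tilde I(\alpha+\beta),$$
where
$$\tilde I(j)=\int_0^\infty r^{j+n-4}(1+r^2)^{\frac52-n}dr,\qquad \frac{\tilde I(j+2)}{\tilde I(j)}=\frac{n-3+j}{n-4-j}.$$
Up to a positive factor, $V'(1)$ is the quadratic form in $(f_2,f_4,f_6)$ with matrix
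$$\begin{pmatrix}\dfrac{2(n-8)(n-10)}{n+3}&3(n-10)&4(n+5)\\[2mm] 3(n-10)&4(n+7)&\dfrac{5(n+5)(n+11)}{n-12}\\[2mm] 4(n+5)&\dfrac{5(n+5)(n+11)}{n-12}&\dfrac{6(n+5)(n+7)(n+17)}{(n-12)(n-14)}\end{pmatrix}.$$
The upper left $2\times2$ minor is
$$-\frac{(n-10)(n^2-55n+178)}{n+3},$$
which is negative for $n\ge52$. With $k=n-30$, the determinant is
$$-\frac{16(n+5)\,(48k^4+3802k^3+101023k^2+919337k+501380)}{(n+3)(n-12)^2(n-14)},$$
which is negative for $n\ge30$.

In both ranges of $n$ we can therefore choose $f_2,\dots,f_d$ with $V'(1)<0$ and $f_d\ne0$. We have $V>0$ on $(0,1]$ and $V(0)=0$. So there is $s_0\in(0,1)$ with
$$\max_{[s_0,1]}V>\max\{V(s_0),V(1)\}.$$

### Step 2: the metric

Let $\Omega$ be the ball of small radius $r_0$ about $0$. Put $t_j=2^{-j}r_0$ for $j\ge1$, and let $D_j$ be the ball of radius $t_j/4$ about $t_je_n$. The projections of these balls to the axis are disjoint.

Fix smooth functions $\sigma_j:\mathbb R\to[0,1]$ that are positive exactly on $\{|t-t_j|<t_j/16\}$. Let $b(t)=t^{\ell-\ell_*(n)}$ if $\ell<\infty$, and $b(t)=e^{-1/t^2}$ if $\ell=\infty$. For numbers $0<\mu_j\le\bar\mu_j$, define
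$$\sigma=\sum_j\mu_j\sigma_j,\qquad h(x)=b(x_n)\sum_\alpha f_\alpha\,\sigma(x_n)^{d-\alpha}|x'|^{\alpha-2}A(x'),\qquad g=e^h .$$
We require $\bar\mu_j\|\sigma_j\|_{C^{j+2}}\le2^{-j}$ and $\bar\mu_j\le t_j^{\,j}$. The bounds $\bar\mu_j$ will be decreased in Step 4.

Then $\sigma$ is smooth and vanishes to infinite order at $0$. Also $h=O(|x|^2)$, with a $C^2$ bound independent of $r_0$ and of the $\mu_j$.

For finite $\ell$, the Taylor series of $h$ at $0$ is $f_d\,x_n^{\ell-\ell_*(n)}|x'|^{d-2}A$. This is a nonzero element of $\mathcal P_{\ell+2}$, so $\ell(g)=\ell$ by Lemma 6. For $\ell=\infty$ the Taylor series vanishes, so again $\ell(g)=\ell$.

Let $X$ be the space of functions in $H_0^1(\Omega)$ that are even in $x'$. We give it the Euclidean Dirichlet inner product, whose norm we now denote by $\|\cdot\|$. Put
$$J(u)=\int_\Omega\big(|du|_g^2+c_nR_gu^2-m^2u_+^{p+1}\big)\,dx .$$
Its quadratic part is $(1+O(r_0^2))\|u\|^2$. The map $x'\mapsto-x'$ is an isometry of $g$. So for small $r_0$, critical points of $J$ on $X$ are nonnegative weak solutions of $-L_gu=\kappa u^p$. We regard $J'(u)$ as an element of $X$ and $J''(u)$ as an operator on $X$.

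### Step 3: one bubble

By the choice of $s_0$, there is a rectangle $G_j=[s_0,1]\times[t_j^-,t_j^+]$, with $\sigma_j>0$ on $[t_j^-,t_j^+]$, such that the function
$$F_j(s,t)=b(t)^2\sigma_j(t)^{2d}V(s)$$
satisfies
$$\gamma_j:=\max_{G_j}F_j-\max_{\partial G_j}F_j>0 .$$
Fix a cutoff $\chi_j\in C_c^\infty(D_j)$ that is radial about $t_je_n$ and equal to $1$ on the concentric ball of half the radius. For $z_j=(s,t)\in G_j$, put
$$\lambda=\mu_j\sigma_j(t)s,\qquad \Theta_j=\chi_j\,\lambda^{-m}B\big((x-te_n)/\lambda\big).$$

In the estimates for the $j$-th bubble, $O$ and $o$ refer to $\mu_j\to0$. They may depend on $j$. They are uniform in all bubble parameters and in the other numbers $\mu_i$.

We claim that, with a dimensional constant $E_0$,
$$\|J'(\Theta_j)\|=O(\mu_j^{d+1}),\qquad J(\Theta_j)=E_0-\frac{c_n}4\,\mu_j^{2d}\big(F_j(z_j)+o(1)\big). \tag{20}$$

We have $\operatorname{tr}h=0$ and $h(x)(x-te_n)=0$. So on functions of $\varrho=|x-te_n|$, the gradient and Laplacian of $g$ are the Euclidean ones. On $D_j$ we have $|\partial^ih|\le C(\mu_j+\varrho)^{d-i}$ for $i\le2$. Since $\operatorname{div}h=0$, (F5) gives
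$$R_g=-\tfrac14|\partial h|^2+O\big((\mu_j+\varrho)^{2d-1}\big)=O\big((\mu_j+\varrho)^{d-1}\big).$$
Also $\Theta_j\le C\mu_j^m(\mu_j+\varrho)^{2-n}$. Hence $\|R_g\Theta_j\|_{L^{2n/(n+2)}}=O(\mu_j^{d+1})$. The cutoff contributes $O(\mu_j^m)$ to $J'$ and $O(\mu_j^{2m})$ to $J$. This proves the first estimate.

In the variable $y=(x-te_n)/\lambda$, the field $\mu_j^{-d}h$ converges locally in $C^1$ to $b(t)\sigma_j(t)^dH(sy')$. Its gradient is bounded by $C\langle y\rangle^{d-1}$. Dominated convergence gives the second estimate.

### Step 4: a reduction uniform in the number of bubbles

Fix $k$ and $z\in G_1\times\dots\times G_k$, and let $\Theta=\sum_{j\le k}\Theta_j$. Using $(\lambda,t)$ as coordinates on $G_j$, put
$$Z_j^0=\lambda\partial_\lambda\Theta_j,\qquad Z_j^1=\lambda\partial_t\Theta_j .$$
Let $\mathcal T$ be the span of these $2k$ functions, and let $\Pi$ be the orthogonal projection of $X$ onto $\mathcal T^\perp$.

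*Claim.* If $r_0$ and the $\bar\mu_j$ are small, then $\Pi J''(\Theta)$ is invertible on $\mathcal T^\perp$, and its inverse is bounded by a constant depending only on $n$.

Since the supports of the $\Theta_j$ are disjoint,
$$\tfrac12J''(\Theta)=I-\sum_{j\le k}K_j+O(r_0^2),\qquad \langle K_jw,w'\rangle=\kappa p\int_\Omega\Theta_j^{p-1}ww' .$$
Let $\pi_j$ be the orthogonal projection onto $X_j=X\cap H_0^1(D_j)$. The spaces $X_j$ are mutually orthogonal.

The function $(I-\pi_j)w$ is harmonic in $D_j$, so it is bounded by $C_j\|w\|$ on $\operatorname{supp}\chi_j$. Moreover $\Theta_j^{p-1}\to0$ in $L^{2n/(n+2)}$. Hence $\|K_j-\pi_jK_j\pi_j\|=o(1)$. By decreasing the $\bar\mu_j$, we make the sum of these errors over all $j$ as small as we like. It therefore suffices to treat each block $I-\pi_jK_j\pi_j$ on $X_j$.

After rescaling, $\pi_jK_j\pi_j$ converges in norm to the compact operator $K$ defined by the potential $\kappa pB^{p-1}$. Here $K$ acts on the functions in $\dot H^1(\mathbb R^n)$ that are even in $y'$. By stereographic projection, the kernel of $I-K$ is spanned by $B\omega_{n+1}$ and $B\omega_n$. These are nonzero multiples of the limits of $Z_j^0$ and $Z_j^1$. This proves the claim.

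Since $p<2$, we have $\|J''(\Theta+w)-J''(\Theta)\|\le C(n)\|w\|^{p-1}$. So there is a small $\delta=\delta(n)$ such that
$$\|w-w'\|\le C\,\|\Pi J'(\Theta+w)-\Pi J'(\Theta+w')\| \tag{21}$$
for all $w,w'\in\mathcal T^\perp$ of norm at most $\delta$.

By (20), $J'(\Theta)=\sum_jJ'(\Theta_j)$ is as small as we like, uniformly in $k$, once the $\bar\mu_j$ are small. The contraction principle gives a unique $w_k(z)\in\mathcal T^\perp$ with
$$\|w_k\|<\delta,\qquad \Pi J'(\Theta+w_k)=0 .$$
It is $C^1$ in $z$. Put $\Phi_k(z)=J(\Theta+w_k)$, with $w_0=0$ and $\Phi_0=0$.

Interior critical points of $\Phi_k$ give critical points of $J$. To see this, write $J'(\Theta+w_k)=\sum c_j^aZ_j^a$ and differentiate the constraints $\langle w_k,Z_j^a\rangle=0$. The equations $\lambda\partial_\lambda\Phi_k=\lambda\partial_t\Phi_k=0$ for the $j$-th bubble become a homogeneous linear system for $(c_j^0,c_j^1)$ alone. Its matrix is the Gram matrix of $Z_j^0,Z_j^1$, up to an error of size at most $C(n)\delta$. So all the $c_j^a$ vanish.

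### Step 5: adding one bubble

We claim that, as $\mu_k\to0$,
$$\Phi_k(z_1,\dots,z_k)-\Phi_{k-1}(z_1,\dots,z_{k-1})=E_0-\frac{c_n}4\,\mu_k^{2d}\big(F_k(z_k)+o(1)\big). \tag{22}$$

Let $\bar u=\sum_{j<k}\Theta_j+w_{k-1}$. On $D_k$ it solves $-L_g\bar u=\kappa\bar u_+^p$, and its $L^{p+1}$ norm there is at most $C\delta$. For small $\delta$, Moser iteration gives $|\bar u|\le C_k$ on $\operatorname{supp}\chi_k$, with $C_k$ independent of all the $\mu_i$. Therefore
$$\big|(\bar u+\Theta_k)_+^{p+1}-\bar u_+^{p+1}-\Theta_k^{p+1}\big|\le C(\Theta_k+\Theta_k^p),$$
$$\big|(\bar u+\Theta_k)_+^p-\bar u_+^p-\Theta_k^p\big|\le C\min(\Theta_k,\Theta_k^{p-1})\le C\Theta_k^{1/2}.$$
Direct integration gives
$$\int_\Omega\big(\Theta_k+\Theta_k^p+|\Delta Z_k^a|\big)=O(\mu_k^m),\qquad \|\Theta_k^{1/2}\|_{L^{2n/(n+2)}}=O(\mu_k^{m/2}).$$
The cross term in the quadratic part of $J(\bar u+\Theta_k)$ is $2\kappa\int_\Omega\bar u_+^p\Theta_k$. Also $\Pi J'(\bar u)=0$. Using (20) and $m>2d$, we obtain
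$$J(\bar u+\Theta_k)=J(\bar u)+J(\Theta_k)+O(\mu_k^m),\qquad \|\Pi J'(\bar u+\Theta_k)\|=o(\mu_k^d).$$

Next, $\langle w_{k-1},Z_k^a\rangle=-\int_\Omega\bar u\,\Delta Z_k^a=O(\mu_k^m)$. So $\hat w=\Pi w_{k-1}$ differs from $w_{k-1}$ by $O(\mu_k^m)$. The last two estimates therefore also hold with $\Theta+\hat w$ in place of $\bar u+\Theta_k$.

By (21), $\|w_k-\hat w\|=o(\mu_k^d)$. Since $J'(\Theta+w_k)$ is orthogonal to $w_k-\hat w$, we get
$$J(\Theta+\hat w)-J(\Theta+w_k)=o(\mu_k^{2d}).$$
Together with (20), this proves (22).

### Step 6: conclusion

Choose the $\mu_j$ so small that the term $o(1)$ in (22) is at most $\gamma_k/8$ in absolute value for each $k$. This is possible because that term is uniform in the other $\mu_i$. Also let the $\mu_j$ decrease so fast that, for every $j$,
$$\sum_{i>j}\mu_i^{2d}\big(\max_{G_i}F_i+\gamma_i\big)\le\tfrac18\gamma_j\mu_j^{2d}.$$
This fixes the metric $g$.

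Suppose $z_j\in\partial G_j$ for some $j\le k$, and replace $z_j$ by a maximum point of $F_j$. Summing (22) shows that $\Phi_k$ decreases by at least
$$\frac{c_n}4\,\mu_j^{2d}\Big(\gamma_j-\frac{\gamma_j}4-\frac{\gamma_j}4\Big)>0 .$$
So $\Phi_k$ attains its minimum at an interior point $z^{(k)}$. By Step 4,
$$u_k=\sum_{j\le k}\Theta_j(z_j^{(k)})+w_k(z^{(k)})$$
is a nonnegative weak solution in $\Omega$.

Along a diagonal subsequence, $z_j^{(k)}\to z_j$ for every $j$, and $w_k\rightharpoonup w$ in $H^1_0(\Omega)$. The function
$$u=\sum_{j\ge1}\Theta_j(z_j)+w$$
is then a nonnegative weak solution in $H^1_{loc}(\Omega\setminus\{0\})$. It is locally bounded there by Trudinger's regularity theorem.

Let $\lambda_j\le\mu_j$ be the scale of the $j$-th bubble. On the ball of radius $\lambda_j$ about its centre, the $L^{p+1}$ norm of $\Theta_j$ is a fixed positive constant. The $L^{p+1}$ norm of $w$ on that ball tends to zero as $j\to\infty$. So for large $j$,
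$$\sup_{D_j}u\ge c\lambda_j^{-m}\ge c\,t_j^{-jm}.$$
In particular $u\not\equiv0$. By the strong maximum principle and elliptic regularity, $u$ is positive and smooth on $\Omega\setminus\{0\}$. The last inequality gives $\limsup_{x\to0}|x|^Ku=\infty$ for every $K$. Theorem 2 is proved. ∎

## References

[Be] A. Besse, *Einstein Manifolds*, Springer, 1987.

[Br] S. Brendle, Blow-up phenomena for the Yamabe equation, *J. Amer. Math. Soc.* 21 (2008).

[BM] S. Brendle, F. C. Marques, Blow-up phenomena for the Yamabe equation II, *J. Differential Geom.* 81 (2009).

[CGS] L. Caffarelli, B. Gidas, J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, *Comm. Pure Appl. Math.* 42 (1989).

[G] M. Günther, Conformal normal coordinates, *Ann. Global Anal. Geom.* 11 (1993).

[GLM] L. Gong, Y. Y. Li, A. Matos, On the sharp vanishing order of the Weyl tensor at a blow-up point for the Yamabe equation in all dimensions, arXiv:2611.33646.

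[H1] Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong, L. Zhang, Isolated singularities of solutions to the Yamabe equation in higher dimensions I, arXiv:2609.28323.

[H2] Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong, L. Zhang, Isolated singularities of solutions to the Yamabe equation in higher dimensions II, arXiv:2610.24703.

[HHW] Q. Han, J.-Y. Hung, N. Wu, A parametrization of solutions to the Yamabe equation with isolated singularity, arXiv:2610.19984.

[HLL] Q. Han, X. Li, Y. Li, Asymptotic expansions of solutions of the Yamabe equation and the $\sigma_k$-Yamabe equation near isolated singular points, *Comm. Pure Appl. Math.* 74 (2021).

[HXZ] Z.-C. Han, J. Xiong, L. Zhang, Asymptotic behavior of solutions to the Yamabe equation with an asymptotically flat metric, *J. Funct. Anal.* 285 (2023), 109982.

[KMPS] N. Korevaar, R. Mazzeo, F. Pacard, R. Schoen, Refined asymptotics for constant scalar curvature metrics with isolated singularities, *Invent. Math.* 135 (1999).

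[KMS] M. Khuri, F. C. Marques, R. Schoen, A compactness theorem for the Yamabe problem, *J. Differential Geom.* 81 (2009).

[LP] J. Lee, T. Parker, The Yamabe problem, *Bull. Amer. Math. Soc.* 17 (1987).

[LZ] Y. Y. Li, L. Zhang, Compactness of solutions to the Yamabe problem II, *Calc. Var. Partial Differential Equations* 24 (2005).

[M] F. C. Marques, Isolated singularities of solutions to the Yamabe equation, *Calc. Var. Partial Differential Equations* 32 (2008).

[XZ] J. Xiong, L. Zhang, Isolated singularities of solutions to the Yamabe equation in dimension 6, *Int. Math. Res. Not.* (2022); arXiv:2006.13279.
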